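# Rigid frameworks and graph hypersurfaces: the completion conjecture, and the curves that occur as $c_2$ invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the $c_2$ invariant, the leading $q$-adic coefficient of the point count of a graph hypersurface, counts infinitesimally rigid plane frameworks over $\mathbf F_q$. From this we prove the Brown–Schnetz completion conjecture for all prime powers. We also determine the curves over $\mathbf Q$ that occur as $c_2$ invariants of primitive graphs: they are exactly those of genus at most one. In particular, every elliptic curve over $\mathbf Q$ occurs, already for a graph of maximum degree at most five.

## 1. Introduction

For a graph $G$ let $\Psi_G=\sum_T\prod_{e\notin T}\alpha_e$, summed over spanning trees. Kontsevich asked whether the number $[\Psi_G]$ of zeros of $\Psi_G$ over $\mathbf F_q$ is a polynomial in $q$. Stanley [St] related this to counting invertible symmetric matrices with prescribed zero entries. Lewis, Liu, Morales, Panova, Sam and Zhang [L+, §5] ask when such counts are polynomial. They also show that the leading term at $q=1$ of a matrix count with prescribed zeros counts rook placements. This paper concerns the leading term of $[\Psi_G]$ at $q=0$.

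If $G$ is connected with at least three vertices, then $q^2$ divides $[\Psi_G]$. Schnetz [S1] defined
$$c_2^{(q)}(G)=[\Psi_G]/q^2 \bmod q .$$
We put $c_2^{(q)}(G)=0$ for disconnected $G$, consistently with $\Psi_G=0$.

A connected graph with $n$ vertices is **primitive** if it has $2n-2$ edges and any $n'$ vertices, $2\le n'<n$, span at most $2n'-3$ edges. These are the graphs whose Feynman period converges. The $c_2$ invariant is the part of the point count expected to govern the period [BS1].

### Previous results

**Completion.** Deleting different vertices from a 4-regular graph gives the same period. Brown and Schnetz conjectured in 2010 that it also gives the same $c_2^{(q)}$, for every prime power $q$ [BS1, Conjecture 4].

The case $q=2$ was proved by Yeats [Y] and Hu–Yeats [HY], and the case of prime $q$ by Panzer–Yeats [PY]. Panzer and Yeats leave proper prime powers open and announce work on them with Brown. The value $c_2^{(p)}$ determines $c_2^{(p^s)}$ modulo $p$, but not modulo $p^s$ [EY].

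**Which varieties occur.** Belkale and Brosnan [BB] disproved Kontsevich's conjecture by showing that every scheme's point count is a $\mathbf Q(q)$-linear combination of the $[\Psi_G]$. This does not describe the count of a single graph, or its $c_2$ invariant.

A few modular forms of weight at least 3 are proved to occur as $c_2$ invariants [BS1, Lo]. Computer searches [BS2, S2] found finitely many quadratic characters. They also found numerical matches, for $p\le 97$, with elliptic curves of conductors 11, 14, 15, 17, 36 and 37. To my knowledge it was not known that infinitely many elliptic curves occur.

### New results

Let $H$ be a graph with $m$ vertices and $2m-3$ edges. The *rigidity matrix* of a placement $\pi:V(H)\to\mathbf F_q^2$ has two columns for each vertex and one row for each edge. Row $ij$ has $\pi(i)-\pi(j)$ in the columns of $i$, has $\pi(j)-\pi(i)$ in those of $j$, and is zero elsewhere. Call $\pi$ **rigid** if the rows are independent. Let $R(H;abc)$ be the number of rigid placements that send the vertices $a,b,c$ to $(0,0),(1,0),(0,1)$.

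**Theorem 1.** *Let $G$ be a simple graph with $m+1$ vertices and $2m$ edges. Let $v$ be a vertex of degree 3, with neighbours $a,b,c$. For every prime power $q$,*
$$c_2^{(q)}(G)\equiv -R(G-v;abc)\pmod q .$$

**Theorem 2 (completion).** *Let $\Gamma$ be a connected simple 4-regular graph. Then $c_2^{(q)}(\Gamma-v)=c_2^{(q)}(\Gamma-w)$ for all vertices $v,w$ and all prime powers $q$.*

Completed primitive graphs with at least five vertices are simple [BS2, §2.1], so this proves the conjecture.

For a nonzero integer $D\equiv0,1 \pmod 4$, put $\chi_D(p^s)=\left(\frac Dp\right)^s$, using the Kronecker symbol. For an elliptic curve $E/\mathbf Q$, put $a_q(E)=q+1-\#E(\mathbf F_q)$, counting points on a minimal Weierstrass model. "Almost all $q$" means all prime powers outside finitely many characteristics.

**Theorem 3.** *Let $D$ be as above and let $E_1,\dots,E_r$ be elliptic curves over $\mathbf Q$, with $r\ge0$.*

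*(a) There is a primitive graph $G$ of maximum degree at most 5 such that, for almost all $q$,*
$$c_2^{(q)}(G)\equiv-\chi_D(q)\,a_q(E_1)\cdots a_q(E_r)\pmod q .$$

*(b) For $r=0$ the congruence can be achieved for all $q$.*

*(c) For every $j\in\mathbf Q$ there are infinitely many $E/\mathbf Q$ with invariant $j$ for which some such graph has $c_2^{(q)}\equiv-a_q(E)$ for all $q$.*

**Theorem 4.** *Let $\mathcal X/\mathbf Q$ be a smooth, projective, geometrically connected curve. There is a primitive graph with $c_2^{(q)}\equiv\#\mathcal X(\mathbf F_q)-1 \pmod q$ for almost all $q$ if and only if $\mathcal X$ has genus at most one.*

The "no curves" conjecture [BS2, Conjecture 26] says that elliptic curves do not occur for primitive graphs of maximum degree 4. We do not settle it. If it holds, our bound 5 is optimal.

## 2. Preliminaries

Write $k=\mathbf F_q$. Congruences are modulo $q$ unless stated otherwise. For polynomials on $k^n$, with $n\ge1$, let $[F_1,\dots,F_r]$ be the number of common zeros. Let $\langle F\rangle$ be the number of points with $F\ne0$. We use two counting facts.

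**(A)** (Ax [Ax].) If $\sum\deg F_i<n$, then $[F_1,\dots,F_r]\equiv0$. In particular $\langle F\rangle\equiv0$ if $\deg F<n$.

**(B)** Let $f,g$ be affine-linear functions on $k^2$. If their linear parts are independent, then $\langle fg\rangle=(q-1)^2\equiv1$. Otherwise $\langle fg\rangle\equiv0$, because $fg$ is invariant under a line of translations.

### Systems

We need a slight generalization of frameworks. Let $U$ be a $k$-vector space of dimension $n\ge2$. A **bar** is a symmetric bilinear form on $U$. For $u,r\in U^*$ write
$$u^2=u\otimes u,\qquad u\cdot r=u\otimes r+r\otimes u .$$

A **placement** is a pair $\pi=(\xi,\eta)\in U^2$. Put $\pi(u)=(u(\xi),u(\eta))\in k^2$. The **row** of a bar $Q$ is $(Q(\xi,\cdot),Q(\eta,\cdot))\in k^2\otimes U^*$. Thus $u^2$ has row $\pi(u)\otimes u$, and $u\cdot r$ has row $\pi(u)\otimes r+\pi(r)\otimes u$. By symmetry of $Q$, every row is killed by the functional
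$$\theta_\pi(z\otimes u)=\det(z,\pi(u)).$$

A **system** is a list $A$ of $2n-1$ bars. A placement is **rigid** if the rows of $A$ are independent. This depends only on the span of $A$.

The next two lemmas are versions of the pure condition of White and Whiteley [WW] and its factorization.

**Lemma 5.** *There is a polynomial $C(\pi)$ such that*
$$\det(\text{rows of }A,\ \rho)=C(\pi)\,\theta_\pi(\rho)\qquad(\rho\in k^2\otimes U^*).\tag{1}$$
*It satisfies $C(g\pi)=(\det g)^{n-1}C(\pi)$ identically in the $2\times2$ matrix $g$. A placement is rigid exactly when $C(\pi)\ne0$.*

*Proof.* For generic $\pi$, the left side of (1) is linear in $\rho$ and vanishes on $\ker\theta_\pi$. So (1) holds with $C$ a rational function. The coefficients of $\theta_\pi$ are, up to sign, the coordinates of $\pi$. These are coprime, so $C$ is a polynomial.

Applying $g$ to $\pi$ and $\rho$ multiplies the left side by $(\det g)^n$ and $\theta_\pi(\rho)$ by $\det g$. This gives the second claim. The last follows from (1), since $\theta_\pi\ne0$ for $\pi\neq0$, and $C(0)=0$. ∎

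So $C$ has bidegree $(n-1,n-1)$ in $(\xi,\eta)$. A rigid placement spans a plane $\langle\xi,\eta\rangle\subseteq U$, and rigidity depends only on that plane. For $\omega\in\Lambda^2U^*$ define
$$R(U,A,\omega)=\#\{\text{rigid planes on which }\omega\ne0\}.$$

For a graph $H$, take $U=k^{V(H)}/\text{constants}$. Identify each vertex with its coordinate function, so that differences of vertices lie in $U^*$. Give the edge $ij$ the bar $(i-j)^2$. With $\omega=(b-a)\wedge(c-a)$ we recover $R(H;abc)$.

**Lemma 6.** *Let $W\subseteq U^*$ have dimension $d\ge1$. Suppose $A=A_0\sqcup B$, where $A_0$ consists of $2d-1$ bars in $W\otimes W$. Then $\pi$ is rigid if and only if the rows of $A_0$ are independent and the rows of $B$ form a basis of $k^2\otimes(U^*/W)$.*

*Proof.* Sufficiency is clear. Conversely, suppose $\pi$ is rigid. Then $\pi$ is nonzero on $W$, so the rows of $A_0$ span the hyperplane $\ker\theta_\pi$ of $k^2\otimes W$. Any combination of rows of $B$ lying in $k^2\otimes W$ lies in this hyperplane, and so is trivial. ∎

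For independent $u,s\in U^*$, let $\Delta(u,s)=\{u^2,s^2,u\cdot s\}$. It spans all symmetric tensors on $\langle u,s\rangle$, as do the bars $u^2,s^2,(u\pm s)^2$ of a triangle. Its rows are independent exactly when $\pi(u),\pi(s)$ are independent.

## 3. Proof of Theorem 1

Put $H=G-v$ and $N=2m-3$. If $G$ is disconnected, so is $H$. Translations of one component of $H$ then show that no placement is rigid, and both sides vanish.

Assume $G$ is connected. Let $\Phi=\sum_F\prod_{e\notin F}\alpha_e$, summed over spanning forests of $H$ with two trees, one containing $a$ and the other containing $b,c$. We start from the formula of Brown and Schnetz, valid for all prime powers:
$$c_2^{(q)}(G)\equiv-[\Psi_H\Phi]\equiv\langle\Psi_H\Phi\rangle.\tag{2}$$
See [BS1, Corollary 28 and Theorem 29], and [HY, §2] for this form. The polynomial $\Psi_H\Phi$ is homogeneous of degree $N$ in $N$ variables.

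**Step 1: invert the variables.** Put $D_1=\sum_T\prod_{e\in T}x_e$ and $D_2=\sum_F\prod_{e\in F}x_e$, over the same trees and forests of $H$. Then $\Psi_H\Phi$ and $D_1D_2$ are two dehomogenizations of one form of multidegree $(2,\dots,2)$ on $(\mathbf P^1)^N$, with coordinates $(\alpha_e:x_e)$.

Consider the stratum where $x_e=0$ exactly for $e\in S$. It is an affine space of dimension $N-|S|$. On it the form is zero or has degree $N-2|S|$. By (A), the strata with $S\neq\emptyset$ contribute $0$ modulo $q$ to the number of points where the form is nonzero. The same holds with $\alpha$ and $x$ exchanged. Hence
$$c_2^{(q)}(G)\equiv\langle D_1D_2\rangle=q^N-[D_1]-[D_2]+[D_1,D_2]\equiv[D_1,D_2].$$
The last step uses (A), since $\deg D_i\le m-1<N$.

**Step 2: choose kernel vectors.** Let $L(x)$ be the weighted Laplacian of $H$. By the all-minors matrix-tree theorem [Ch], $D_1$ is its minor omitting row and column $a$. Likewise $\pm D_2$ is its minor omitting rows $a,c$ and columns $a,b$.

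Identify $U$ with the vectors vanishing at $a$. A nonempty projective space has $1$ point modulo $q$. So $[D_1,D_2]$ is congruent to the number of triples $(x,[\xi],[\eta])\in k^N\times\mathbf P(U)^2$ with
$$\eta_b=0,\qquad (L\xi)_i=0\ \ (i\ne a),\qquad (L\eta)_i=0\ \ (i\ne a,c).$$

For fixed $\xi,\eta$, these are $N$ homogeneous linear equations in $x$. Their matrix is the transposed rigidity matrix of $(\xi,\eta)$, with both columns of $a$ and the second column of $c$ removed. By (1), its determinant is $\pm\xi_cC(\xi,\eta)$. The number of solutions $x$ is $1$ if this is nonzero, and a multiple of $q$ otherwise.

**Step 3: sum over planes.** It remains to count, in each rigid plane $\Pi$, the pairs of distinct points $[\xi],[\eta]\in\mathbf P(\Pi)$ with $\eta_b=0$ and $\xi_c\ne0$. Let $\beta,\gamma$ be the restrictions of the coordinates $b,c$ to $\Pi$. The number of pairs is:

- $q-1$ if $\beta,\gamma$ are independent;
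- $q$ if they are nonzero and proportional;
- $q^2$ if $\beta=0\ne\gamma$;
- $0$ if $\gamma=0$.

The total is congruent to $-R(H;abc)$. ∎

## 4. Proof of Theorem 2

The key is the classical projective invariance of infinitesimal rigidity (see [WW]). We prove the form we need in every characteristic.

**Lemma 7.** *Let $H$ have $m\ge3$ vertices, $2m-3$ edges, and degrees $d_i$. For $P_i=(x_i,y_i,z_i)$ put*
$$\widehat C(P)=\prod_i z_i^{d_i-1}\cdot C\big((x_i/z_i,\ y_i/z_i)_i\big).$$
*Then $\widehat C$ is a polynomial, homogeneous of degree $d_i-1$ in $P_i$. The condition $\widehat C(P)\ne0$ is invariant under $\mathrm{GL}_3(k)$.*

*Proof.* Fix a vertex $a$, and let $c\ne a$. The minor used in Step 2 equals $\pm(\xi_c-\xi_a)C$ and has degree at most $d_i$ in $\pi(i)$. Letting $c$ vary shows that $C$ has degree at most $d_i-1$ in $\pi(i)$ for every $i$. So $\widehat C$ is a polynomial.

By translation invariance and Lemma 5, the stabilizer of the plane $z=0$ multiplies $\widehat C$ by nonzero scalars. This stabilizer and the swap $x\leftrightarrow z$ generate $\mathrm{GL}_3(k)$. It remains to treat the swap.

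In the same minor, multiply row $ij$ by $z_iz_j$. Its entries at vertex $i$ become
$$X=x_iz_j-z_ix_j,\qquad Y=y_iz_j-z_iy_j.$$
The determinant becomes
$$\pm(x_cz_a-z_cx_a)\prod_{i\ne a,c}z_i\cdot\widehat C .$$
The swap sends $X$ to $-X$ and $Y$ to $(x_iY-y_iX)/z_i$. At vertex $c$ only the $X$ column is present. So the swap multiplies the determinant by $\pm\prod_{i\ne a,c}x_i/z_i$. Hence it sends $\widehat C$ to $\pm\widehat C$. ∎

**Lemma 8.** *Let $\dim U=n\ge3$, and let $F$ be a polynomial on $U^2$ with $F(g\pi)=(\det g)^nF(\pi)$ identically. Suppose that $F$ lies in the cube of the ideal $(u(\xi),u(\eta))$ for some nonzero $u\in U^*$. Then the number of planes on which $F\ne0$ is divisible by $q$.*

*Proof.* Such a plane is not contained in $\ker u$. So it has a basis with $u(\eta)=0$ and $u(\xi)=1$. Fix $[\eta]$. The possible planes correspond to $\xi$ modulo $\eta$, which ranges over an affine space of dimension $n-2$. The form $F(\cdot,\eta)$ has degree $n$ and is divisible by $u(\xi)^3$. It therefore has degree at most $n-3$ on this affine space. Apply (A). ∎

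*Proof of Theorem 2.* Since $\Gamma$ is connected, we may assume that $v,w$ are adjacent. Let $a,b,c$ be the other neighbours of $v$, and $a',b',c'$ those of $w$. The two triples may overlap. The graph $H=\Gamma-v-w$ has $m$ vertices and $2m-3$ edges. By Theorem 1 we must show
$$R(H;abc)\equiv R(H;a'b'c').$$

Let $\tau=q^3(q+1)(q^2+q+1)$ be the number of ordered non-collinear triples in $\mathbf P^2(k)$. Let $M$ be the number of $P\in\mathbf P^2(k)^{V(H)}$ such that $\widehat C(P)\neq0$ and neither $P_a,P_b,P_c$ nor $P_{a'},P_{b'},P_{c'}$ are collinear. By Lemma 7, $M/\tau$ is an integer. It is symmetric in the two triples, so it suffices to prove
$$R(H;abc)\equiv M/\tau .$$

Let $T$ be the number of pairs $(P,\ell)$ such that

- $\widehat C(P)\ne0$;
- $P_a,P_b,P_c$ are not collinear;
- $\ell$ is a line through none of $P_{a'},P_{b'},P_{c'}$.

We count these pairs in two ways.

*First fix $P_a,P_b,P_c$.* This divides the count by $\tau$. The number of lines avoiding three non-collinear points is $(q-1)^2\equiv1$. If the three points lie on a line $\ell_0$, each other point of $\ell_0$ lies on exactly $q$ lines avoiding them, so the number is divisible by $q$. Hence $T/\tau\equiv M/\tau$.

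*Now fix $\ell=\{z=0\}$ instead.* This divides the count by $q^2+q+1$. Sort the configurations by $S=\{i:P_i\in\ell\}$, a set disjoint from $\{a',b',c'\}$. Take $z_i=0$ for $i\in S$ and $z_i=1$ otherwise, and translate $P_{a'}$ to $(0,0,1)$. The remaining coordinates form a pair $(x,y)\in U^2$, where $U=k^{V(H)\setminus a'}$ has dimension $n=m-1$. The polynomial
$$F_S=\widehat C(P)\det(P_a,P_b,P_c)$$
transforms by $(\det g)^{n}$.

Let $i\in S$. Since $i$ is not adjacent to $w$, we have $d_i=3$ if $i\in\{a,b,c\}$ and $d_i=4$ otherwise. In both cases $F_S$ is homogeneous of degree $3$ in $(x_i,y_i)$. In particular, $F_S\ne0$ forces $P_i\neq0$.

Let $N_S$ be the number of planes in $U$ on which $F_S\ne0$. There are $q^2$ translations, each plane has $q(q-1)^2(q+1)$ bases, and each point of $\ell$ has $q-1$ representatives. Therefore
$$T/\tau=\sum_S(q-1)^{2-|S|}N_S .$$
Here $q-1$ is invertible modulo $q$. If $S\ne\emptyset$, then $m\ge4$, and $N_S\equiv0$ by Lemma 8. Finally $N_\emptyset=R(H;abc)$. So $T/\tau\equiv R(H;abc)$, as required. ∎

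## 5. Reduction rules

The first rule extends the double-triangle reduction [BY, BS1] from graphs to systems. The extension matters because $e$ need not be a difference of two vertices.

**Rule 1.** *Let $e,u,s\in U^*$ be independent. Listing $e^2$ only once on the left,*
$$R\big(U,\ \Delta(e,u)\cup\Delta(e,s)\cup B,\ \omega\big)\equiv R\big(\ker e,\ \Delta(u,s)\cup B,\ \omega\big).$$

*Proof.* Let $F(\xi,\eta)$ be $\omega(\xi,\eta)$ times the determinant of the rows of $B$ modulo $\langle e,u,s\rangle$. It has bidegree $(n-2,n-2)$ and is unchanged by $\xi\mapsto\xi+\lambda\eta$.

Modulo $\langle e,u\rangle$, the rows of $s^2$ and $e\cdot s$ are $\pi(s)\otimes s$ and $\pi(e)\otimes s$. So two applications of Lemma 6 show that the left side counts the planes on which $e\wedge u$, $e\wedge s$ and $F$ are all nonzero. Such a plane has a basis with $e(\eta)=0$ and $e(\xi)=1$. The conditions become $u(\eta)s(\eta)\ne0$ and $F\neq0$.

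Fix $[\eta]$. Then $F(\cdot,\eta)$ is a form of degree $n-2$ on the $(n-1)$-dimensional space $U/\langle\eta\rangle$. By (A),
$$(q-1)\,\#\{\xi: e(\xi)=1,\ F\ne0\}+\#\{\xi: e(\xi)=0,\ F\ne0\}\equiv0 .$$
So we may replace the condition $e(\xi)=1$ by $e(\xi)=0$.

Each plane $\Pi\subseteq\ker e$ with $F\ne0$ is then counted $\#\{\eta\in\Pi:u(\eta)s(\eta)\ne0\}$ times. By (B), this is congruent to $1$ if $u\wedge s\ne0$ on $\Pi$, and to $0$ otherwise. By Lemma 6, the total is congruent to the right side. ∎

In the next two rules $U^*=U'^*\oplus\langle s\rangle$ with $\dim U'\ge2$. The list $B$ consists of bars on $U'$, and $u,r,r'\in U'^*$ with $u\ne0$. Given a plane in $U'$ with a chosen basis, the planes of $U$ mapping onto it correspond to the values $\pi(s)\in k^2$.

**Rule 2.** *Let $Q=\lambda s^2+s\cdot r+Q'$, where $Q'$ is a bar on $U'$. Let $\omega\in\Lambda^2U'^*$. Then*
$$R\big(U,\ \Delta(u,s)\cup\{Q\}\cup B,\ \omega\big)\equiv R\big(U',\ \{u^2,u\cdot r\}\cup B,\ \omega\big).$$

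*Proof.* A plane with $\omega\ne0$ maps onto a plane of $U'$. Fix the latter. Let $\Lambda(z)$ be the determinant of $z\otimes r$ and the rows of $B$, taken modulo $\langle u\rangle$.

By Lemma 6 with $W=\langle u,s\rangle$, rigidity means that two affine-linear functions of $z=\pi(s)$ are nonzero. Their linear parts are $\det(\pi(u),z)$ and $\Lambda(z)$. These are independent exactly when $\Lambda(\pi(u))\ne0$. By Lemma 6 with $W=\langle u\rangle$, this is rigidity for the system on the right. Apply (B). ∎

**Rule 3.** $\ R\big(U,\ \{s^2,(s+u)^2\}\cup B,\ (s+r')\wedge r\big)\equiv R(U',B,u\wedge r)$.

*Proof.* By Lemma 6 with $W=U'^*$, a plane is rigid exactly when it maps onto a $B$-rigid plane and $\det(\pi(s),\pi(u))\ne0$. Apply (B) to this function of $\pi(s)$ and to $\det(\pi(s)+\pi(r'),\pi(r))$. ∎

We also need three facts about graphs. Below, $(G,v)$ is a pair as in Theorem 1, and $R(G)$ means $R(G-v;abc)$.

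**Lemma 9 (products).** *Let $(G_1,v_1)$ and $(G_2,v_2)$ be such pairs. Delete the edges of a triangle of $G_1-v_1$. Glue in $H_2=G_2-v_2$, identifying the neighbours of $v_2$ with the vertices of that triangle. The resulting pair $(G,v_1)$ has $R(G)\equiv R(G_1)R(G_2)$.*

*Proof.* Fix a pinned placement of $G_1-v_1$. Apply Lemma 6 to the triangle in $G_1-v_1$, and to $H_2$ in $G-v_1$. The condition on the remaining edges is the same in both cases. So we need only count the extensions that are rigid on $H_2$.

If the triangle's vertices are not collinear, there are $R(G_2)$ extensions. If they lie on a line, consider the $q$ shears fixing that line pointwise. These act freely on the extensions, because a rigid placement is not contained in a line. So the number of extensions is then divisible by $q$. ∎

**Lemma 10 (degrees).** *Suppose the vertices of $G$ of degree at least 6 are covered by vertex-disjoint triangles of $G-v$. Then there is a pair $(G',v)$ of maximum degree at most 5 with $R(G')\equiv R(G)$ for all $q$.*

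*Proof.* Let $x$ have degree $r+2\ge6$ and lie in the chosen triangle $xyz$. Delete $x$ and the edge $yz$. Insert a strip $w_0=y,\ w_1,\dots,w_r,\ w_{r+1}=z$, with all edges $w_iw_{i+1}$ and $w_iw_{i+2}$. Reattach the other $r$ edges of $x$, one to each of $w_1,\dots,w_r$.

The new vertices have degree at most 5, and the other degrees are unchanged. The disjoint triangles $w_0w_1w_2$ and $w_{r-1}w_rw_{r+1}$ replace $xyz$ in the cover. Rule 1, applied with $e=w_1-w_2,\dots,w_{r-1}-w_r$ in turn, recovers the original system. Repeat for each vertex of degree at least 6. ∎

**Lemma 11 (primitivity).** *If $R(G)\not\equiv0$ for some $q$, then $G$ is primitive.*

*Proof.* The graph $H=G-v$ has a rigid placement, so it is connected. Take $m'\ge2$ vertices of $H$, and let $W$ be spanned by their differences. The rows of the edges among them are independent elements of $(k^2\otimes W)\cap\ker\theta_\pi$. If there are any such edges, $\pi$ is nonzero on $W$, so there are at most $2m'-3$ of them.

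A set violating primitivity must therefore be $V'\cup\{v\}$, where $V'$ contains $a,b,c$, has size $m'<m$, and spans exactly $2m'-3$ edges. Fix a pinned rigid placement of $V'$. By Lemma 6, its rigid extensions are the points where a determinant $J$ of size $2(m-m')$ is nonzero. The entries of $J$ are affine-linear in the $2(m-m')$ remaining coordinates.

The part of $J$ of degree $2(m-m')$ is the same determinant with all of $V'$ placed at the origin. This vanishes identically, since the rotation $(\eta,-\xi)$ is in its kernel. By (A), the number of extensions is divisible by $q$. So $R(G)\equiv0$, a contradiction. ∎

## 6. Graphs with prescribed integer parameters

### Rods

Let $\mathrm{Rod}_1$ be the triangle $x_0x_1t_1$. Obtain $\mathrm{Rod}_{i+1}$ from $\mathrm{Rod}_i$ by adding four vertices $y_i,z_i,x_{i+1},t_{i+1}$ and eight edges:
$$t_iy_i,\qquad\text{the triangle }y_iz_ix_{i+1},\qquad x_{i-1}z_i,\quad x_ix_{i+1},\qquad t_{i+1}x_i,\quad t_{i+1}z_i .$$
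In $\mathrm{Rod}_L$, the vertices $x_0,\dots,x_L$ are *marked* and $t_L$ is the *tip*. The others are *auxiliary*.

**Lemma 12.** *Suppose a system contains the edges of $\mathrm{Rod}_L$, and the differences between one marked vertex and the other vertices of the rod are part of a basis of $U^*$. Suppose the other bars and $\omega$ do not involve the auxiliary vertices. Then $R$ is unchanged modulo $q$ if we remove the auxiliary vertices, impose*
$$x_i=x_0+iu\qquad(u=x_1-x_0),$$
*and replace the rod's edges by $\Delta(u,t_L-x_0)$.*

*Proof.* For $L=1$ there is nothing to prove. For $L=i+1$, first reduce $\mathrm{Rod}_i$ by induction. Put $w=x_{i+1}-z_i$ and $s=z_i-x_{i-1}$. Then make four moves.

1. The vertex $t_i$ occurs only in $\Delta(u,t_i-x_0)$ and $(t_i-y_i)^2$. Rule 2 removes it and leaves $u^2$ and $u\cdot(y_i-x_0)$.

2. The vertex $y_i$ now occurs only in $\Delta(w,y_i-z_i)$ and $u\cdot(y_i-x_0)$. Rule 2 removes it and leaves $w^2$ and $w\cdot u$. Together with $u^2$, these form $\Delta(u,w)$.

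3. Put $e=w-u$. Then $\Delta(u,w)$ has the same span as $\Delta(e,u)$. The edges $x_{i-1}z_i$ and $x_ix_{i+1}$ have bars $s^2$ and $(s+e)^2$. Rule 1 imposes $w=u$ and leaves $\Delta(u,s)$.

4. Put $e'=s-u=z_i-x_i$. Then $\Delta(u,s)$ has the same span as $\Delta(e',u)$. The two rod edges at $t_{i+1}$ form a second triangle with $e'^2$. Rule 1 imposes $z_i=x_i$ and leaves $\Delta(u,t_{i+1}-x_i)$.

Now $x_{i+1}=x_i+u$, and the last triangle has the same span as $\Delta(u,t_{i+1}-x_0)$. The triples $e,u,s$ and $e',u,t_{i+1}-x_i$ are independent in every characteristic, so every move is valid for every $q$. ∎

### Bodies

Let $L\ge2$. Take two copies of $\mathrm{Rod}_{2L}$, identify their middle marked vertices to a single vertex $o$, and join their tips $t,t'$ by an edge. Call the result a *body*. It has $16L-3$ vertices and $2(16L-3)-3$ edges.

Suppose the rest of a system meets the body only in marked vertices, and use $o$ as origin. Lemma 12 reduces the body to $\Delta(u,t)$, $\Delta(w,t')$ and $(t-t')^2$, where $u,w$ are the steps of the two rods. Two applications of Rule 2, as in moves 1 and 2, reduce these to $\Delta(u,w)$.

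Thus a body acts as a single triangle $\Delta(u,w)$, and its marked vertices become the linear forms $iu$ and $iw$ for $|i|\le L$.

### The basic graph

Let $\ell_1,\dots,\ell_5\in\mathbf Zu\cup\mathbf Zw$, not necessarily distinct. Regard them as marked vertices of a sufficiently large body. Add five vertices $X,Y,Z,v',v$ and the edges
$$XY,\ YZ,\ ZX,\qquad X\ell_1,\ Y\ell_2,\ Z\ell_3,\qquad v'Y,\ v'\ell_5,\qquad vX,\ v\ell_4,\ vv'.$$
The result $G(\ell)$ is simple, with $16L+2$ vertices and $2(16L+1)$ edges. So Theorem 1 applies to $(G(\ell),v)$.

**Proposition 13.** *Let $\mathcal C\subseteq\mathbf P^1_{(X:Y)}\times\mathbf P^1_{(u:w)}$ be the zero locus of*
$$\Theta=(\ell_4-\ell_1)(\ell_2-\ell_3)\,Y(X-Y)+(\ell_5-\ell_2)(\ell_3-\ell_1)\,X(X-Y)+(\ell_4-\ell_5)(\ell_1-\ell_2)\,XY .$$
*Then $R(G(\ell))\equiv1-\#\mathcal C(\mathbf F_q)$ for every $q$.*

*Proof.* Remove $v'$ by Rule 3, remove $Z$ by Rule 2, and reduce the body. We are left with a four-dimensional $U$ with coordinates $u,w,X,Y$. The bars are
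$$\Delta(u,w),\quad (X-\ell_1)^2,\quad (Y-\ell_2)^2,\quad (X-Y)^2,\quad (X-Y)\cdot(X-\ell_3),$$
and $\omega=\pm(X-\ell_4)\wedge(Y-\ell_5)$.

Let $e_1,e_2,d,r$ be the images under $\pi$ of $X-\ell_1$, $Y-\ell_2$, $X-Y$, $X-\ell_3$. Modulo $\langle u,w\rangle$, the last four rows are
$$(e_1,0),\qquad(0,e_2),\qquad(d,-d),\qquad(d+r,-r).$$
Their determinant is, up to sign,
$$K=\det(e_1,r)\det(e_2,d)-\det(e_1,d)\det(e_2,r-d).$$
By Lemma 6, we must count the planes on which $u\wedge w$, $\omega$ and $K$ are all nonzero.

The Grassmannian of planes in $U$ is a quadric in $\mathbf P^5$. The three forms have degrees $1,1,2$ in the Plücker coordinates. By (A), the common zero locus on the Grassmannian of at most two of them has $1$ point modulo $q$. Inclusion–exclusion gives
$$R\equiv1-3+3-\#\{u\wedge w=\omega=K=0\}.$$

The subspaces $\{u=w=0\}$ and $\{X=\ell_4,\ Y=\ell_5\}$ are complementary. A plane with $u\wedge w=\omega=0$ meets each in a line. So it is spanned by a vector $\xi$ in the first, with coordinates $(X,Y)$, and a vector $\eta$ in the second, with coordinates $(u,w)$. In this basis,
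$$e_1=(X,\ell_4-\ell_1),\quad e_2=(Y,\ell_5-\ell_2),\quad d=(X-Y,\ell_4-\ell_5),\quad r=(X,\ell_4-\ell_3).$$
Then $\det(e_1,r)=X(\ell_1-\ell_3)$ and $\det(e_2,r-d)=Y(\ell_2-\ell_3)$. Substitution gives $K=\Theta$. ∎

## 7. Proof of Theorem 3

**Quadratic characters.** Take $\ell_1=w$ and $\ell_i=n_iu$ for $i\ge2$. Then $\Theta=u(wF+uF')$ for binary quadratic forms $F,F'$, where
$$F=(n_3-n_2)\,Y(X-Y)+(n_2-n_5)\,X(X-Y)+(n_4-n_5)\,XY .$$
Every integral binary quadratic form arises in this way. Choose $F=X^2+\epsilon XY-hY^2$ with $D=\epsilon^2+4h$.

The line $u=0$ contributes $q+1$ points to $\mathcal C$. On $u=1$, each $(X:Y)$ with $F\ne0$ contributes one point, and each other $(X:Y)$ contributes $0$ or $q$. Hence, for every $q$,
$$R\equiv\#\{(X:Y):F=0\}-1=\chi_D(q).\tag{3}$$

**Elliptic curves with a point.** Suppose $E'/\mathbf Q$ has a rational point $P$ of order greater than 4, possibly infinite. Put $P$ at the origin with horizontal tangent:
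$$y^2+a_1xy+a_3y=x^3+a_2x^2 .$$
Here $a_3\ne0$ by smoothness. We have $-2P=(-a_2,0)$ and $2P=(-a_2,a_1a_2-a_3)$. So $3P\neq0$ gives $a_2\ne0$, and $4P\ne0$ gives $a_1a_2\ne a_3$. Rescale $a_i\mapsto\rho^ia_i$ with $\rho=a_2/(a_1a_2-a_3)$. The coefficients then take the form
$$a_1=\kappa+1,\qquad a_2=\mu,\qquad a_3=\kappa\mu,\qquad \kappa,\mu\in\mathbf Q^\times .$$

In a rational plane with basis $\ell_2,\ell_3$, put
$$\ell_1=\ell_5=0,\qquad \ell_4=\kappa\ell_2-\mu\ell_3 .$$
These points lie on two crossing lines. Use the lines $\ell_1\ell_2$ and $\ell_3\ell_4$ if $\mu\ne-1$, or $\ell_1\ell_3$ and $\ell_2\ell_4$ if $\kappa\ne1$. In the remaining case the points form a parallelogram, and we use its diagonals.

Move the origin to the crossing point, and choose $u,w$ along the two lines so that all $\ell_i$ lie in $\mathbf Zu\cup\mathbf Zw$. This defines a basic graph.

Since $\Theta$ depends only on differences of the $\ell_i$, we may compute it with the original origin. Its discriminant in $(X,Y)$ is the binary quartic
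$$\delta=\ell_3^2(\ell_2+\ell_4)^2-4\ell_2^2\ell_3\ell_4 .$$
At $(\ell_2,\ell_3)=(-x/\kappa,1)$ we obtain
$$\kappa^2\delta=4x^3+4a_2x^2+(a_1x+a_3)^2 .$$
The right side equals $(2y+a_1x+a_3)^2$ on $E'$. So $\delta$ has four simple roots, one of them at $\ell_3=0$.

For almost all $q$, the roots stay simple, so $\Theta$ vanishes identically on no fibre over $(u:w)$. Each fibre then has as many points as $\delta$ has square roots there. Thus $\#\mathcal C(\mathbf F_q)=\#E'(\mathbf F_q)$, and
$$R\equiv a_q(E')\qquad\text{for almost all }q.\tag{4}$$

**Twisting.** Let $E:y^2=f(x)$ be any elliptic curve over $\mathbf Q$. Choose $x_0\in\mathbf Q$ that is not the abscissa of a point of $E(\overline{\mathbf Q})$ of order at most 4. The twist $E':f(x_0)y^2=f(x)$ has the rational point $(x_0,1)$, of order greater than 4. Let $d$ be a squarefree integer in the square class of $f(x_0)$. Then $a_q(E)=\chi_{4d}(q)\,a_q(E')$ for almost all $q$.

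So $\chi_D(q)\prod a_q(E_i)$ is, for almost all $q$, a product of values (3) and (4) of basic graphs $G_1,\dots,G_s$.

**Assembling the graph.** Start with $G_1$. For $i=1,\dots,s-1$, use Lemma 9 to replace the triangle $XYZ$ of $G_i$ by $G_{i+1}-v$. Identify $X,Y,Z$ of $G_i$ with $v',X,\ell_4$ of $G_{i+1}$, respectively. The resulting graph has $R\equiv\prod R(G_i)$.

With these identifications, every vertex outside the bodies has degree at most 5. The unmarked vertices of the bodies have degree at most 4. The marked vertices are covered by the triangles $x_0x_1t_1$ and $y_iz_ix_{i+1}$. These triangles are disjoint once we discard, in each body, one of the two through $o$. Lemma 10 therefore gives a graph $G$ of maximum degree at most 5 with the same $R$ modulo every $q$. By Theorem 1 it has the required $c_2$ invariant.

To see that $G$ is primitive, take a large prime $p$ that splits completely in all the fields $\mathbf Q(E_i[3])$. Then $a_p(E_i)\equiv2\pmod 3$ and $|a_p(E_i)|\le2\sqrt p<p$. So $R(G)\not\equiv0\pmod p$, and Lemma 11 applies. This proves (a). Part (b) follows because (3) holds for every $q$.

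**Part (c).** Choose $E'$ with invariant $j$ and a rational point of order greater than 4. Let $\Sigma$ be a finite set of primes containing 2, the bad primes of $E'$, and the exceptions to (4).

Choose a squarefree $d$ such that the twist $E=E'_d$ has additive reduction at each $p\in\Sigma$. It suffices that $d$ be a $p$-adic square where $E'$ is additive, and divisible by $p$ at the other primes of $\Sigma$. There are infinitely many such $d$.

Put $D=4d\prod_{p\in\Sigma}p^2$, and assemble the basic graphs for $\chi_D$ and $E'$ as above. If $q$ is prime to $D$, then $R\equiv\chi_D(q)a_q(E')=a_q(E)$. Otherwise $\chi_D(q)=0$, so $R\equiv0$. In that case $E$ has additive reduction, so $a_q(E)=0$ as well. ∎

## 8. Proof of Theorem 4

A curve of genus zero has $q+1$ points for almost all $q$. The primitive graph $K_{3,4}$ has $c_2=0$ [BS2, §1.3]. A curve of genus one has as many points as its Jacobian for almost all $q$, so Theorem 3(a) applies with $D=1$.

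Conversely, suppose that a primitive graph $G$ realizes a curve $\mathcal X$ of genus $g\ge2$. A primitive graph with at least three vertices is simple and has a vertex of degree 3, so (2) applies.

We first recall an argument of Esipova and Yeats [EY]. The polynomial $F=\Psi_H\Phi$ is homogeneous of odd degree $N$ in $N$ variables. Let $h_q$ be the coefficient of $\prod\alpha_e^{q-1}$ in $F^{q-1}$. Summing $F^{q-1}$ over $\mathbf F_q^N$ gives
$$c_2^{(q)}\equiv-h_q\pmod p .$$
Modulo $p$ we have $F^{p^2-1}=F(\alpha)^{p-1}F(\alpha^p)^{p-1}$. By homogeneity, a monomial of $F^{p-1}$ with all exponents congruent to $-1$ modulo $p$ has all exponents equal to $p-1$. Hence $h_{p^2}\equiv h_p^2\pmod p$.

Let $\lambda_1,\dots,\lambda_{2g}$ be the Frobenius eigenvalues of $\mathcal X$ at a large prime $p$. By hypothesis, $h_{p^s}\equiv\sum\lambda_i^s\pmod p$. It follows that $p$ divides the integer
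$$e_2=\sum_{i<j}\lambda_i\lambda_j=\tfrac12\Big(\big(\textstyle\sum\lambda_i\big)^2-\sum\lambda_i^2\Big).$$

We finish with a standard argument on ordinary primes (see [Og]). Put $M=\binom{2g}{2}$, and fix a prime $l>2M$. Choose $p$ large and split completely in the $l$-torsion field of the Jacobian. Then $e_2\equiv M$ and $p\equiv1$ modulo $l$. By Weil's theorem, $|e_2/p|\le M$. So $e_2/p=M$, which forces $\lambda_i\lambda_j=p$ for all $i\ne j$.

Since $2g\ge3$, all the $\lambda_i$ are then equal, with common value $\pm\sqrt p$. Their sum is irrational, although it must be an integer. This contradiction completes the proof. ∎
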